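# A simple AH algebra with no homomorphism from its opposite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a simple separable unital AH algebra $A$ with a unique tracial state such that every $*$-homomorphism $A^{\mathrm{op}}\to A\otimes\mathcal K$ is zero. In particular, a simple separable nuclear C\*-algebra need not be isomorphic, or even Morita equivalent, to its opposite.

## 1. Introduction

Phillips [P2] constructed a simple separable unital C\*-algebra that is not isomorphic to its opposite. It is weakly dense in a nonhyperfinite $\mathrm{II}_1$ factor, so it is not nuclear. The best related results that I know are the following.

- Phillips and Viola [PV1, PV2] constructed simple separable **exact** examples, including uncountably many that satisfy the UCT. These are not nuclear.
- Farah and Hirshberg [FH] constructed simple nuclear examples that are **nonseparable**, assuming Jensen's diamond principle.
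- There are separable nuclear examples that are **not simple** [P1].
- Dadarlat, Hirshberg and Phillips [DHP] constructed simple separable nuclear algebras with group actions that are not **equivariantly** isomorphic to their opposites.

Whether a simple separable nuclear example exists is Question 8.3 of [PV1]; see also the introduction of [DHP]. To my knowledge this question has remained open. We answer it, in a stronger form than was asked.

**Theorem A.** *There is a simple separable unital AH algebra $A$, with a unique tracial state, such that every $*$-homomorphism $A^{\mathrm{op}}\to A\otimes\mathcal K$ is zero.*

Being AH, the algebra is nuclear and stably finite, and it satisfies the UCT. Theorem A follows from a more precise result.

**Theorem B.** *There are simple separable unital AH algebras $A^\varepsilon$, indexed by $\varepsilon\in\{+,-\}^{\mathbb N}$, each with a unique tracial state, such that $(A^\varepsilon)^{\mathrm{op}}\cong A^{-\varepsilon}$ and the following are equivalent:*

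1. *$\varepsilon_m=\delta_m$ for all sufficiently large $m$;*
2. *$A^\varepsilon\otimes\mathcal K\cong A^\delta\otimes\mathcal K$;*
3. *there is a nonzero $*$-homomorphism $A^\varepsilon\to A^\delta\otimes\mathcal K$.*

Thus there are continuum many algebras as in Theorem A, none of which embeds in the stabilization of another.

**Corollary C.** *The algebra $A$ is not stably isomorphic to any C\*-algebra that is isomorphic to its own opposite. In particular, it is not stably isomorphic to the complexification of a real C\*-algebra, or to the full or reduced untwisted C\*-algebra of a locally compact Hausdorff groupoid with a Haar system.*

We do not claim the additional properties of stable rank one, real rank zero and trivial $K_1$ that hold for the nonnuclear examples in [P2]. Our algebras cannot be $\mathcal Z$-stable: the Elliott invariant classifies unital simple separable nuclear $\mathcal Z$-stable UCT algebras (see [CGSTW]), and it does not distinguish an algebra from its opposite.

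**Method.** The inductive system is of Villadsen's second type [V]. Given a homomorphism into the limit, we pass to the set where certain off-diagonal matrix blocks vanish. An Euler class shows that this set is cohomologically large. Elliott, Li and Niu [ELN] used such a zero set to produce a simple AH algebra that is not singly generated, and Lemma 6.1 is a version of their argument.

On a space lying over the zero set, the homomorphism yields an isomorphism of vector bundles. The main new ingredient, Proposition 4.2, supplies bundles for which that isomorphism is impossible. The obstruction is a relation among Massey products modulo a large prime. The Frobenius map makes it insensitive to matrix amplification and to the earlier stages of the system.

## 2. Conventions

Compact spaces are metrizable. A *manifold* is smooth, closed and connected, unless a boundary is mentioned. Homomorphisms of C\*-algebras preserve adjoints.

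Vector bundles are complex and Hermitian. We write $V^\vee$ for the dual of $V$, $nV$ for the direct sum of $n$ copies, and $\mathbf 1$ for the trivial line bundle. We write $\mathcal E(V)$ for the C\*-algebra of continuous sections of $\operatorname{End}(V)$. Pullbacks along coordinate projections are usually suppressed.

We use Alexander–Spanier cohomology with coefficients in a prime field $\mathbb F_p$. It agrees with Čech cohomology on compact spaces and with singular cohomology on CW complexes. Chern classes and the Euler class $\operatorname{eu}$ are reduced modulo $p$. Besides basic algebraic topology, we use three facts.

- **(H1)** A class on a compact space that vanishes on the intersection of a decreasing sequence of closed sets vanishes on one of them. A class that vanishes on a closed set vanishes on a neighbourhood of it [S, §6.6].
- **(H2)** A continuous surjection of compact spaces whose fibres have the cohomology of a point induces an isomorphism in cohomology (Vietoris–Begle, [S, §6.9]).
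- **(H3)** If a finite group $G$ of order prime to $p$ acts freely on a compact space $Z$, then $H^*(Z/G)\to H^*(Z)$ is injective [Bre, §III.7].

**Massey products.** Let $x,y,z$ be classes of even degree with $xy=yz=0$. Choose representing cocycles $\hat x,\hat y,\hat z$ and cochains $\alpha,\beta$ with $\partial\alpha=\hat x\hat y$ and $\partial\beta=\hat y\hat z$, where $\partial$ is the coboundary. The Massey product $\langle x,y,z\rangle$ is the set of all resulting classes $[\alpha\hat z-\hat x\beta]$.

This set does not depend on the representing cocycles, and any two of its elements differ by an element of the ideal $(x,z)$. It satisfies $f^*\langle x,y,z\rangle\subseteq\langle f^*x,f^*y,f^*z\rangle$ and $\langle -x,-y,-z\rangle=-\langle x,y,z\rangle$. For a class $D$ of even degree,

$$
D^3\langle x,y,z\rangle\subseteq\langle D^2x,y,zD\rangle
=\langle (Dx)D,y,Dz\rangle\subseteq\langle Dx,Dy,Dz\rangle. \tag{2.1}
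$$

For the first inclusion, replace a defining pair $(\alpha,\beta)$ by $(\hat D^2\alpha,\beta\hat D)$. For the second, replace a defining pair $(\alpha,\beta)$ by $(\alpha,\hat D\beta)$.

## 3. Line bundles that cannot be simultaneously dualized

In this section $p$ is an odd prime and $q$ is a positive integer.

**Lemma 3.1.** *There is a simply connected manifold $M$ with line bundles $F_1,F_2,F_3$ such that the classes $x_j=c_1(F_j)^q$ satisfy $x_1x_2=x_2x_3=0$, and $\langle x_1,x_2,x_3\rangle$ contains a class $\mu\in H^{6q-1}(M)$ outside the ideal $(x_1,x_3)$.*

*Proof.* Let $F_1,F_2,F_3$ be the tautological line bundles on $B=(\mathbb{CP}^q)^3$. Let $M_1\to B$ be the sphere bundle of $qF_1\oplus qF_2$. Let $M\to M_1$ be the sphere bundle of the pullback of $qF_2\oplus qF_3$. Both fibres are $S^{4q-1}$, so $M$ is simply connected.

The two Euler classes $x_1x_2$ and $x_2x_3$ vanish on $M$ and are linearly independent on $B$. Since $B$ has no odd cohomology, the two Gysin sequences give $H^{4q-1}(M)=0$. The ideal $(x_1,x_3)$ is therefore zero in degree $6q-1$. It remains to find a nonzero element of the Massey product.

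Choose representing cocycles on $B$, with $\hat x_1$ pulled back from a cocycle on the first factor that vanishes on a base point $*$. On the disc bundle of $qF_1\oplus qF_2$, choose a cocycle $\theta$ that vanishes on $M_1$ and represents the Thom class. Then
$$\hat x_1\hat x_2-\theta=\partial\tilde\alpha$$
for some cochain $\tilde\alpha$. Its restriction $\alpha$ to $M_1$ satisfies $\partial\alpha=\hat x_1\hat x_2$.

On the disc over $(*,*,*)$ we have $\partial\tilde\alpha=-\theta$. So $\alpha$ restricts to a cocycle on the boundary sphere, and the connecting homomorphism sends its class to a generator. In particular that class is nonzero.

Choose $\beta$ on $M$ with $\partial\beta=\hat x_2\hat x_3$, and put $\mu=[\alpha\hat x_3-\hat x_1\beta]$. Over $\{*\}\times\{*\}\times\mathbb{CP}^q$, the first sphere bundle is trivial and the second has a constant section lying in $qF_2$. This gives a map $\iota:S^{4q-1}\times\mathbb{CP}^q\to M$ with $\iota^*\hat x_1=0$. Hence
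$$\iota^*\mu=[\iota^*\alpha]\,\iota^*x_3.$$
The first factor is a nonzero class from the sphere, and the second is the top class of $\mathbb{CP}^q$. So $\mu\ne0$. ∎

**Proposition 3.2.** *There are an oriented manifold $S$, line bundles $F_1,\dots,F_d$ on $S$ with classes $s_j=c_1(F_j)$, and a nonzero class $\kappa\in H^{\dim S}(S)$, with the following property. Suppose that $Z$ is compact, $f,g:Z\to S$ are continuous, and $D\in H^*(Z)$ is homogeneous of even degree. If*
$$D\,(f^*s_j^q+g^*s_j^q)=0\qquad(1\le j\le d),$$
*then $D^3g^*\kappa=0$.*

*Proof.* Put $\ell=q(6q-1)$ and $\Sigma=M^{2q}\times\mathbb{CP}^\ell$. This space carries $d=6q+1$ line bundles: three from each copy of $M$, and the tautological bundle on $\mathbb{CP}^\ell$. Let $v$ be the first Chern class of the last one. Write $x_{k1},x_{k2},x_{k3},\mu_k$ for the classes from the $k$th copy of $M$.

For any space mapping to $\Sigma$, let $I$ denote the ideal in its cohomology generated by the pullbacks of all $x_{k1}$ and $x_{k3}$. By Lemma 3.1 and the Künneth formula, the classes $v^\ell$ and $\mu_1\cdots\mu_{2q}$ are linearly independent in $H^*(\Sigma)/I$. Both have degree $2\ell$.

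Let $\Sigma'$ be a CW model of the homotopy fibre of the map $\Sigma\to K(\mathbb F_p,2\ell)$ representing $\zeta=v^\ell-\mu_1\cdots\mu_{2q}$. The homotopy fibre of $\Sigma'\to\Sigma$ is $K(\mathbb F_p,2\ell-1)$. By the Serre spectral sequence, $H^*(\Sigma)\to H^*(\Sigma')$ is bijective in degrees at most $2\ell-2$, and its kernel in degree $2\ell$ is $\mathbb F_p\zeta$. It follows that on $\Sigma'$,

$$v^\ell=\mu_1\cdots\mu_{2q}\qquad\text{and}\qquad v^\ell\notin I. \tag{3.1}$$

Indeed, an expression of $v^\ell$ in the generators of $I$ would have coefficients of degree $2\ell-2q$, and these come from $\Sigma$. We would get $v^\ell-c\zeta\in I$ on $\Sigma$ for some $c\in\mathbb F_p$, contradicting linear independence.

The space $\Sigma'$ is simply connected with finitely generated homotopy groups, so we may take it to have finite skeleta. Then (3.1) holds on its $(2\ell+1)$-skeleton. That skeleton is homotopy equivalent to a compact connected codimension-zero submanifold with boundary $U$ of a Euclidean space.

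Let $S$ be the double of $U$. It is orientable and retracts onto $U$. Pull all bundles and classes back along the retraction. Restricting to $U$ shows that (3.1) holds on $S$.

By Poincaré duality, there is $\eta\in H^{\dim S-2\ell}(S)$ that annihilates $I\cap H^{2\ell}(S)$ and satisfies $\kappa:=\eta v^\ell\ne0$. If $x$ is one of the generators of $I$, then $\eta x$ pairs trivially with $H^{2\ell-2q}(S)$. Hence $\eta x=0$.

Now let $f,g,D$ be given, and let $J\subseteq H^*(Z)$ be the ideal generated by $g^*I$. By (2.1) and the hypothesis, both $D^3f^*\mu_k$ and $-D^3g^*\mu_k$ belong to
$$\langle -Dg^*x_{k1},\,-Dg^*x_{k2},\,-Dg^*x_{k3}\rangle .$$
They are therefore congruent modulo $J$. The number $2q$ of factors in (3.1) is even, so replacing them one at a time gives
$$D^3f^*v^\ell\equiv D^3g^*v^\ell\pmod J.$$

On the other hand, $v^\ell=(v^q)^{6q-1}$ is an odd power of $v^q$. The hypothesis thus gives $Df^*v^\ell=-Dg^*v^\ell$. Hence $2D^3g^*v^\ell\in J$. Since $g^*\eta$ annihilates $J$ and $p$ is odd, $D^3g^*\kappa=0$. ∎

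## 4. The building blocks

The next lemma lets us match individual line bundles inside a direct sum.

**Lemma 4.1.** *Let $n,r,t,b$ be positive integers with $t<b$, and let $p$ be a prime not dividing $rb$. There is an integer $K\ge1$ with the following property. Suppose that elements $a_j,a_{ij}$ ($0\le j\le n$, $1\le i\le t$) of a commutative $\mathbb F_p$-algebra satisfy the polynomial identity*

$$\prod_{j=0}^n(T+a_j)^{trb^j}=\prod_{j=0}^n\prod_{i=1}^t(T+a_{ij})^{rb^j}. \tag{4.1}$$

*Then $\Delta^K(a_{ij}-a_j)^t=0$ for all $i,j$, where $\Delta=\prod_{j<k}(a_j-a_k)$.*

*Proof.* It suffices to work in the universal $\mathbb F_p$-algebra $R$ with generators $a_j,a_{ij}$ and relations (4.1).

Map $R$ to a field, and compare the multiplicities of a root $-c$ on the two sides of (4.1). After dividing by $r$, we obtain an equality of integers
$$\sum_{j:\,a_j=c}t\,b^j=\sum_j\#\{i:a_{ij}=c\}\,b^j .$$
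Both sides are expansions in base $b$, so their digits agree. Thus $a_{ij}=a_j$ in the field. Consequently $a_{ij}-a_j$ lies in every prime ideal of $R$, and is nilpotent.

Now work over $R[\Delta^{-1}]$. For $j\ne k$ the element $a_j-a_{ik}$ is a unit, so $T+a_j$ and $T+a_{ik}$ are comaximal. Put
$$U_j=(T+a_j)^t,\qquad V_j=\prod_i(T+a_{ij}),\qquad n_j=rb^j.$$
Comaximality and (4.1) imply that $U_j^{n_j}$ divides $V_j^{n_j}$. These polynomials are monic of the same degree, so they are equal. Therefore
$$(U_j-V_j)\bigl(U_j^{n_j-1}+U_j^{n_j-2}V_j+\dots+V_j^{n_j-1}\bigr)=0.$$
The second factor has invertible leading coefficient $n_j$, so $U_j=V_j$.

Setting $T=-a_{ij}$ gives $(a_j-a_{ij})^t=0$ in $R[\Delta^{-1}]$. Some power of $\Delta$ therefore annihilates these finitely many elements in $R$. ∎

**Proposition 4.2.** *Let $m,r,h\ge1$ and $\nu\ge0$ be integers. There are a prime $p>m$, a manifold $Y$, a submanifold $W\subseteq Y$, and a nonzero bundle $E$ on $Y$ with the following properties.*

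*(a) For $1\le h'\le h$, the Euler classes of $h'E|_W$ and $h'E^\vee|_W$ are nonzero modulo every prime.*

*(b) Let $1\le t\le m$, let $Z$ be compact, and let $\pi,f_1,\dots,f_t:Z\to Y$ be continuous. Let $\Lambda_1,\dots,\Lambda_t$ be line bundles on $Z$. Let $R_1,\dots,R_t$ be rank $r$ bundles on $Z$, each pulled back from a manifold of dimension at most $\nu$. If*

$$(tr)\,\pi^*(\mathbf 1\oplus E)\cong\bigoplus_{i=1}^t\Lambda_i\otimes\bigl(R_i\oplus r f_i^*E^\vee\bigr), \tag{4.2}$$

*then $\pi^*:H^*(Y;\mathbb F_p)\to H^*(Z;\mathbb F_p)$ is not injective.*

*Proof.* Put $b=m+1$. Choose a prime $p>\max(b,r,\nu)$, necessarily odd, and put $q=p^2$. Take $S,F_1,\dots,F_d,\kappa$ from Proposition 3.2. Choose $K$ satisfying Lemma 4.1 for $n=2d$ and all $t\le m$. Then choose
$$N\ge\max\Bigl(h\sum_{j=1}^{2d}b^j,\ \ 3Kpd(2d+1)\Bigr).$$

Let $W=(\mathbb{CP}^N)^d$, with tautological bundles $L_j$ and classes $u_j=c_1(L_j)$. Let $Y=S\times W$, and identify $W$ with $\{*\}\times W$. Define
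$$G_0=\mathbf 1,\qquad G_j=L_j,\qquad G_{d+j}=F_j\otimes L_j^\vee\quad(1\le j\le d),$$
and put
$$E=\bigoplus_{j=1}^{2d}b^jG_j .$$

Each integral Euler class in (a) is, up to sign, a monomial in the $u_j$ of polynomial degree at most $N$. This proves (a).

For (b), put $w_j=c_1(G_j)$, so that $w_0=0$ and $w_j+w_{d+j}=s_j$. Set
$$\Delta=\prod_{0\le j<k\le2d}(w_j^p-w_k^p).$$
We claim that

$$\Delta^{3K}\kappa\ne0\quad\text{in }H^*(Y). \tag{4.3}$$

Since $\kappa$ is a top class of $S$, we may set every $s_j$ equal to zero when computing this product. The $w_j$ then become the distinct linear forms $0,\pm u_1,\dots,\pm u_d$. Thus $\Delta^{3K}$ becomes a nonzero polynomial over $\mathbb F_p$ of degree $3Kpd(2d+1)\le N$. It is nonzero in $H^*(W)$, which proves (4.3).

Assume (4.2). For a bundle $V$ of rank $k$ on $Z$, put
$$C_V(T)=\sum_jc_j(V)T^{k-j}\in H^{\mathrm{even}}(Z)[T].$$
This polynomial is multiplicative under direct sums, and $C_{\Lambda\otimes V}(T)=C_V(T+c_1(\Lambda))$ for a line bundle $\Lambda$.

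Take these polynomials on both sides of (4.2), and apply the Frobenius endomorphism $a\mapsto a^p$ to their coefficients. Since $p>\nu$, we have $c_j(R_i)^p=0$ for $j\ge1$. The result is (4.1), with
$$a_j=\pi^*w_j^p,\qquad a_{ij}=\lambda_i^p-f_i^*w_j^p,\qquad \lambda_i=c_1(\Lambda_i).$$

Put $D=\pi^*\Delta^K$. Since $t<p$, Lemma 4.1 gives $D(a_{1j}-a_j)^p=0$, that is,
$$D\,(\lambda_1^q-f_1^*w_j^q-\pi^*w_j^q)=0\qquad(0\le j\le2d).$$
The case $j=0$ gives $D\lambda_1^q=0$. Adding the equations for $j$ and $d+j$ now gives
$$D\,(f_1^*s_j^q+\pi^*s_j^q)=0\qquad(1\le j\le d).$$

Apply Proposition 3.2 to the $S$-components of $f_1$ and $\pi$. It yields $\pi^*(\Delta^{3K}\kappa)=0$. By (4.3), $\pi^*$ is not injective. ∎

## 5. The algebras

We define manifolds $X_m$ and bundles $P_m^\varepsilon$ on them recursively. The bundle $P_m^\varepsilon$ will depend only on $\varepsilon_1,\dots,\varepsilon_m$, and its rank $r_m$ will not depend on $\varepsilon$. Start with a point $X_0$ and $P_0^\varepsilon=\mathbf 1$.

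Suppose stage $m-1$ has been defined. Each algebra $\mathcal E(P_{m-1}^\varepsilon)$ is finitely generated, being a finitely generated module over the finitely generated C\*-algebra $C(X_{m-1})$. Choose $\gamma_{m-1}\ge1$ so that each of these finitely many algebras has $\gamma_{m-1}$ self-adjoint generators. We take the sequence $(\gamma_m)$ to be nondecreasing.

Apply Proposition 4.2 with this $m$ and with

$$r=r_{m-1},\qquad \nu=\dim X_{m-1},\qquad h=h_m:=m^2\gamma_{m-1}r_{m-1}^2. \tag{5.1}$$

Call the resulting objects $p_m,Y_m,W_m,E_m$. Write $E_m^+=E_m$ and $E_m^-=E_m^\vee$, and put

$$X_m=X_{m-1}\times Y_m,\qquad P_m^\varepsilon=P_{m-1}^\varepsilon\oplus r_{m-1}E_m^{\varepsilon_m}. \tag{5.2}$$

We identify $Y_m$ with a slice $\{*\}\times Y_m\subseteq X_m$.

Once all the spaces are defined, choose points $\xi_m\in X_m$ such that, for every $l$, the projections of $\{\xi_m:m\ge l\}$ are dense in $X_l$. For example, project a sequence in $\prod_mY_m$ that visits each point of a countable dense set infinitely often.

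Identify the last summand in (5.2) with $(P_{m-1}^\varepsilon)_{\xi_{m-1}}\otimes E_m^{\varepsilon_m}$. Put $A_m^\varepsilon=\mathcal E(P_m^\varepsilon)$, and define unital embeddings $A_{m-1}^\varepsilon\to A_m^\varepsilon$ by

$$a\longmapsto\Bigl[(x,y)\mapsto a(x)\oplus\bigl(a(\xi_{m-1})\otimes1\bigr)\Bigr]. \tag{5.3}$$

Let $A^\varepsilon$ be the inductive limit. It is a separable unital AH algebra.

**Lemma 5.1.** *Each $A^\varepsilon$ is simple and has a unique tracial state, and $(A^\varepsilon)^{\mathrm{op}}\cong A^{-\varepsilon}$. If $\varepsilon$ and $\delta$ eventually agree, then $A^\varepsilon$ and $A^\delta$ are stably isomorphic.*

*Proof.* A nonzero closed ideal contains a nonzero element $a$ of some $A_l^\varepsilon$. By density, there is $m\ge l$ such that the image of $a$ in $A_m^\varepsilon$ is nonzero at $\xi_m$. Its image in $A_{m+1}^\varepsilon$ then vanishes nowhere, and so is full. This proves simplicity.

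Tracial states exist because they exist at every stage. For $a\in A_l^\varepsilon$, the normalized fibre trace of its image in $A_m^\varepsilon$ is a constant plus $r_l/r_m$ times the normalized fibre trace of $a$. Every tracial state of $A_m^\varepsilon$ is an average of normalized fibre traces. Hence two tracial states of $A^\varepsilon$ differ on $a$ by at most $2\|a\|r_l/r_m$, which tends to zero as $m\to\infty$.

We have $P_m^{-\varepsilon}=(P_m^\varepsilon)^\vee$. Fibrewise transposition gives isomorphisms $(A_m^\varepsilon)^{\mathrm{op}}\to A_m^{-\varepsilon}$ compatible with (5.3).

Finally, suppose that $\varepsilon_m=\delta_m$ for $m>l$. Run the construction (5.3) from stage $l$, starting with the bundle $P_l^\varepsilon\oplus P_l^\delta$. The limit is simple by the argument above, and it has $A^\varepsilon$ and $A^\delta$ as complementary corners. A full corner of a separable C\*-algebra is stably isomorphic to that algebra [Bro]. ∎

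## 6. From homomorphisms to vector bundles

**Lemma 6.1.** *Let $1\le k\le m$. Let $\varphi:A_m^\varepsilon\to M_k(A^\delta)$ be a homomorphism such that $\varphi(1)$ is a nonzero projection in $M_k(A_m^\delta)$. Let $Q$ be the restriction to $Y_m$ of the range bundle of this projection. Then there are a nonempty compact space $Z$, a continuous map $\pi:Z\to Y_m$ that is injective on cohomology modulo $p_m$, and a unital homomorphism $A_m^\varepsilon\to\mathcal E(\pi^*Q)$.*

*Proof.* Let
$$\Omega=Y_m\times\prod_{n>m}W_n.$$
This space maps naturally to every $X_n$ with $n\ge m$. Let $\mathcal H_n$ be the pullback of $kP_n^\delta$. For $n>m$ we have
$$\mathcal H_n=\mathcal H_{n-1}\oplus\mathcal C_n,\qquad \mathcal C_n\cong kr_{n-1}E_n^{\delta_n}|_{W_n}.$$

The map (5.3) extends an operator on $\mathcal H_{n-1}$ to a block diagonal operator on $\mathcal H_n$. So each $\omega\in\Omega$ defines a representation $\rho_\omega$ of $M_k(A^\delta)$ on the Hilbert space
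$$(\mathcal H_m)_\omega\oplus\bigoplus_{n>m}(\mathcal C_n)_\omega .$$
For fixed $a$ and $n$, the compression of $\rho_\omega(a)$ to $(\mathcal H_n)_\omega$ is continuous in $\omega$. This is clear when $a$ belongs to a finite stage, and follows in general by uniform approximation.

Let $a_1,\dots,a_{\gamma_m}$ be self-adjoint generators of $A_m^\varepsilon$. For $n>m$, the blocks of the operators $\rho_\omega(\varphi(a_i))$ from $\mathcal H_m$ to $\mathcal C_n$ form a continuous section $\sigma_n$ of
$$V_n=\gamma_m\operatorname{Hom}(\mathcal H_m,\mathcal C_n).$$
Let $Z_n\subseteq\Omega$ be the common zero set of $\sigma_{m+1},\dots,\sigma_n$. Put $Z=\bigcap_nZ_n$, and let $\pi:Z\to Y_m$ be the projection.

For $\omega\in Z$, the subspace $(\mathcal H_m)_\omega$ is invariant under all the self-adjoint operators $\rho_\omega(\varphi(a_i))$. It therefore reduces $\rho_\omega\circ\varphi$. Compression gives a homomorphism $A_m^\varepsilon\to\mathcal E(\mathcal H_m|_Z)$ that sends $1$ to the projection onto $\pi^*Q$.

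It remains to prove that $\pi^*$ is injective, which also shows that $Z$ is nonempty. Suppose that a nonzero homogeneous class $\alpha\in H^*(Y_m)$ vanishes on $Z$. By (H1), it vanishes on some $Z_n$. Fix the coordinates beyond $n$, and work on the resulting manifold
$$\Omega_n=Y_m\times W',\qquad W'=W_{m+1}\times\dots\times W_n .$$
Put $V=V_{m+1}\oplus\dots\oplus V_n$.

By (H1), $\alpha$ vanishes on an open neighbourhood of $Z_n\cap\Omega_n$ in $\Omega_n$. The class $\operatorname{eu}(V)$ vanishes on $\Omega_n\setminus Z_n$, where $V$ has a nowhere zero section. These two open sets cover $\Omega_n$, so

$$\alpha\cdot\operatorname{eu}(V)=0\quad\text{in }H^*(\Omega_n). \tag{6.1}$$

On a slice $\{y\}\times W'$ the bundle $\mathcal H_m$ is trivial. There $V_l$ is a sum of $\gamma_mk^2r_mr_{l-1}$ copies of $E_l^{\delta_l}|_{W_l}$. This number is at most $h_l$, by (5.1). Proposition 4.2(a) and the Künneth formula show that $\operatorname{eu}(V)$ restricts to a nonzero class $\beta\in H^*(W')$.

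The component of $\alpha\cdot\operatorname{eu}(V)$ in $H^{\deg\alpha}(Y_m)\otimes H^*(W')$ is therefore $\alpha\otimes\beta\ne0$. This contradicts (6.1). ∎

The next lemma is a splitting principle. Its use of unordered flag manifolds is familiar from the study of commuting tuples in compact Lie groups [Ba].

**Lemma 6.2.** *Let $P$ be a bundle of rank $r\ge1$ on a manifold $X$. Let $Q$ be a bundle of rank $tr$ on a compact space $Z$, where $t\ge1$ is an integer. Let $\psi:\mathcal E(P)\to\mathcal E(Q)$ be a unital homomorphism, and let $p>t$ be prime. Then there are a compact space $\widetilde Z$, a continuous map $\varpi:\widetilde Z\to Z$ that is injective on cohomology modulo $p$, continuous maps $\chi_i:\widetilde Z\to X$, and line bundles $\Lambda_i$ on $\widetilde Z$, such that*
$$\varpi^*Q\cong\bigoplus_{i=1}^t\Lambda_i\otimes\chi_i^*P .$$

*Proof.* Write $\psi_z$ for the representation of $\mathcal E(P)$ on $Q_z$. Let $\widetilde Z$ consist of the tuples $(z,V_1,\dots,V_t)$ in which $Q_z=V_1\oplus\dots\oplus V_t$ is an orthogonal decomposition into $\psi_z$-invariant subspaces of dimension $r$. This is a closed subset of a flag bundle over $Z$, so it is compact. The symmetric group $\mathfrak S_t$ acts freely on it. Let $\varpi$ be the projection to $Z$.

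The irreducible representations of $\mathcal E(P)$ are the point evaluations, all of dimension $r$. So $\psi_z$ has an isotypic decomposition
$$Q_z\cong\bigoplus_jP_{x_j}\otimes\mathbb C^{t_j},\qquad \sum_jt_j=t,$$
with distinct points $x_j$. Its invariant subspaces of dimension $r$ are exactly the spaces $P_{x_j}\otimes L$, where $L\subseteq\mathbb C^{t_j}$ is a line. Hence $\widetilde Z/\mathfrak S_t\to Z$ is surjective, and its fibre over $z$ is
$$\prod_j\mathrm{Fl}_{t_j}/\mathfrak S_{t_j},\qquad \mathrm{Fl}_n=U(n)/U(1)^n.$$

The flag manifold $\mathrm{Fl}_n$ has only even cohomology and has Euler characteristic $n!$. For $n<p$, (H3) shows that $\mathrm{Fl}_n/\mathfrak S_n$ also has only even cohomology. Its Euler characteristic is $1$, so it has the cohomology of a point. By (H2) and (H3), the composite
$$H^*(Z)\to H^*(\widetilde Z/\mathfrak S_t)\to H^*(\widetilde Z)$$
is injective.

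The subspaces $V_i$ form bundles on $\widetilde Z$ with direct sum $\varpi^*Q$. Each carries a continuous family of irreducible representations of $\mathcal E(P)$. The action of the centre $C(X)$ on $V_i$ defines a continuous map $\chi_i:\widetilde Z\to X$.

At every point, the intertwiners from $\chi_i^*P$ to $V_i$ form a one-dimensional space. Testing on a finite generating set exhibits these spaces as the kernel of a bundle map of constant rank. They thus form a line bundle $\Lambda_i$, and evaluation is an isomorphism $\Lambda_i\otimes\chi_i^*P\to V_i$. ∎

## 7. Proofs of the main results

**Proof of Theorem B.** Lemma 5.1 gives the general properties and (1)⇒(2). The implication (2)⇒(3) is immediate.

Assume (3), and let $\varphi:A^\varepsilon\to A^\delta\otimes\mathcal K$ be nonzero. The nonzero projection $\varphi(1)$ is Murray–von Neumann equivalent to a projection $e\in M_k(A_l^\delta)$, for some $k$ and $l$. After conjugating by a partial isometry, we may assume that $\varphi(1)=e$. Then $\varphi$ takes values in $M_k(A^\delta)$.

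We show that $\varepsilon_m=\delta_m$ for every $m>\max(k,l)$. Fix such an $m$, and put
$$t=\operatorname{rank}(e)/r_l\in(0,k],\qquad r=r_{m-1}.$$
At each stage $n\ge l$, the image of $e$ has rank $tr_n$. By (5.3), the restriction to $Y_m$ of its range bundle at stage $m$ is
$$Q\cong(tr)\bigl(\mathbf 1\oplus E_m^{\delta_m}\bigr).$$

Lemma 6.1 gives a nonempty compact space $Z$, a map $\pi_0:Z\to Y_m$ that is injective on cohomology modulo $p_m$, and a unital homomorphism $A_m^\varepsilon\to\mathcal E(\pi_0^*Q)$. Evaluating at a point of $Z$ gives a unital representation of $A_m^\varepsilon$ of dimension $tr_m$. All irreducible representations of $A_m^\varepsilon$ have dimension $r_m$, so $t$ is an integer. Moreover $1\le t\le k<m<p_m$.

Apply Lemma 6.2, and put $\pi=\pi_0\circ\varpi:\widetilde Z\to Y_m$. This map is injective on cohomology modulo $p_m$. Write $\chi_i=(\chi_i',f_i):\widetilde Z\to X_{m-1}\times Y_m$, and put $R_i=(\chi_i')^*P_{m-1}^\varepsilon$. By (5.2),
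$$(tr)\,\pi^*\bigl(\mathbf 1\oplus E_m^{\delta_m}\bigr)\cong\bigoplus_{i=1}^t\Lambda_i\otimes\bigl(R_i\oplus rf_i^*E_m^{\varepsilon_m}\bigr).$$

Suppose that $\varepsilon_m\ne\delta_m$. If $\delta_m=+$, this is an isomorphism of the form (4.2). If $\delta_m=-$, its dual is of that form. In either case the rank $r$ bundles are pulled back from $X_{m-1}$, so Proposition 4.2(b) says that $\pi^*$ is not injective modulo $p_m$. This contradiction proves (1). ∎

**Proof of Theorem A.** Take $A=A^\varepsilon$ for any $\varepsilon$. Then $A^{\mathrm{op}}\cong A^{-\varepsilon}$, and the sequences $\varepsilon$ and $-\varepsilon$ differ in every coordinate. Apply Theorem B. ∎

**Proof of Corollary C.** If $A\otimes\mathcal K\cong B\otimes\mathcal K$ and $B\cong B^{\mathrm{op}}$, then $A^{\mathrm{op}}\otimes\mathcal K\cong A\otimes\mathcal K$. This contradicts Theorem A. The complexification of a real C\*-algebra is isomorphic to its opposite via $b\mapsto\bar b^{\,*}$. Full and reduced groupoid C\*-algebras are isomorphic to their opposites by [BS, Theorem 2.1]. ∎

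## References

[Ba] T. Baird, *Cohomology of the space of commuting n-tuples in a compact Lie group*, Algebr. Geom. Topol. 7 (2007).

[Bre] G. E. Bredon, *Introduction to Compact Transformation Groups*, Academic Press, 1972.

[Bro] L. G. Brown, *Stable isomorphism of hereditary subalgebras of C\*-algebras*, Pacific J. Math. 71 (1977).

[BS] A. Buss and A. Sims, *Opposite algebras of groupoid C\*-algebras*, arXiv:1708.04105.

[CGSTW] J. Carrión, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, *Classifying \*-homomorphisms I: Unital simple nuclear C\*-algebras*, arXiv:2307.06480.

[DHP] M. Dadarlat, I. Hirshberg and N. C. Phillips, *Simple nuclear C\*-algebras not equivariantly isomorphic to their opposites*, arXiv:1602.04612.

[ELN] G. A. Elliott, C. G. Li and Z. Niu, *A simple separable C\*-algebra which is not singly generated*, arXiv:2608.13707.

[FH] I. Farah and I. Hirshberg, *Simple nuclear C\*-algebras not isomorphic to their opposites*, Proc. Natl. Acad. Sci. USA 114 (2017); arXiv:1612.01170.

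[P1] N. C. Phillips, *Continuous-trace C\*-algebras not isomorphic to their opposite algebras*, Internat. J. Math. 12 (2001).

[P2] N. C. Phillips, *A simple separable C\*-algebra not isomorphic to its opposite algebra*, Proc. Amer. Math. Soc. 132 (2004); arXiv:math/0208084.

[PV1] N. C. Phillips and M. G. Viola, *A simple separable exact C\*-algebra not anti-isomorphic to itself*, Math. Ann. 355 (2013); arXiv:1001.3890.

[PV2] N. C. Phillips and M. G. Viola, *The K-theory of a simple separable exact C\*-algebra not isomorphic to its opposite algebra*, arXiv:1309.4142.

[S] E. H. Spanier, *Algebraic Topology*, McGraw-Hill, 1966.

[V] J. Villadsen, *On the stable rank of simple C\*-algebras*, J. Amer. Math. Soc. 12 (1999), 1091–1102.
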